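\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Up}{\Upsilon}
\newcommand{\ep}{\varepsilon}
\newcommand{\pe}{\partial^e}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Lip}{\operatorname{Lip}}

\title[The Remainder in the Weyl Law for $G$-Invariant Widths]{The Remainder in the Weyl Law for the Volume Spectrum and for $G$-Invariant Widths}
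\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a compact Lie group $G$ act by isometries on a closed Riemannian manifold $M^{n+1}$ with cohomogeneity $l\geq 2$. We prove that the $(G,p)$-widths, which grow like $p^{1/l}$, satisfy the Weyl law with remainder $O(p^{1/(3l)}(\log p)^{2/3})$. For trivial $G$ this is a power saving in the Weyl law of Liokumovich-Marques-Neves, and on flat manifolds we show that the remainder is bounded. The main step is that, up to a bounded error, the widths are the Legendre transform of an invariant which is additive under cutting and pasting. Consequently, the volume spectrum stays at bounded distance from a concave sequence, and for a finite group acting effectively the $(G,p)$-width differs from the ordinary $|G|p$-width by a bounded amount. We also obtain a polynomial rate in the equidistribution of minimal hypersurfaces for nearby metrics.
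\end{abstract}

\maketitle

\section{Introduction}

The volume spectrum $\{\omega_p(M)\}$ of a closed Riemannian manifold $M^{n+1}$ is the sequence of min-max values of the area over $p$-parameter sweepouts. Gromov \cite{Gro} and Guth \cite{Guth} showed that it grows like $p^{1/(n+1)}$, and Marques-Neves \cite{MN17} used this growth to find infinitely many minimal hypersurfaces in positive Ricci curvature. Liokumovich-Marques-Neves \cite{LMN} then proved the Weyl law conjectured by Gromov: there is a constant $a(n)>0$ with
\begin{equation}\label{Eq:LMN}
\lim_{p\to\infty}\omega_p(M)\,p^{-\frac1{n+1}}=a(n)\Vol(M)^{\frac n{n+1}}.
\end{equation}
The density \cite{IMN} and the equidistribution \cite{MNS} of minimal hypersurfaces for generic metrics were both deduced from (\ref{Eq:LMN}). The only known value of the constant is $a(1)=\sqrt\pi$. It comes from the formula $\omega_p(S^2)=2\pi\lfloor\sqrt p\rfloor$ of Chodosh-Mantoulidis \cite{CM}.

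Suppose now that a compact Lie group $G$ acts by isometries with cohomogeneity $l$. T.~Wang \cite{W22} built an equivariant Almgren-Pitts theory, defined the $(G,p)$-widths $\omega^G_p(M)$, and bounded them above and below by multiples of $p^{1/l}$. He later proved the equivariant analog of (\ref{Eq:LMN}) in \cite{W23}. For recent related work, see \cite{LW} on infinitely many invariant minimal hypersurfaces, \cite{DH} on an anisotropic Weyl law, and \cite{Tal} on sweepouts by nodal sets.

How fast do the widths approach their asymptotic value? The proof of (\ref{Eq:LMN}) gives no answer, and we know of no earlier rate for general manifolds, or even for a flat torus of dimension at least three.

The difficulty is that only half of Dirichlet-Neumann bracketing is available. The Lusternik-Schnirelmann inequality bounds the widths of a domain from below by the widths of its pieces. This makes the widths of a cube superadditive, so the limit exists, but superadditivity says nothing about the speed of convergence. For the opposite inequality one must assemble a sweepout of the domain from sweepouts of the pieces. The natural construction distributes the $p$ parameters among the pieces in all possible ways. It therefore requires, on each piece, a single family which is efficient for every number of parameters at once. Optimal sweepouts for different $p$ need not fit together into such a family.

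We overcome this by charging a fixed price $\mu$ for each parameter. The resulting min-max value $\Up_\mu$ is additive under cutting, up to the area of the cut. We then show that $\Up_\mu$ determines the widths up to a \emph{bounded} error:
\begin{equation}\label{Eq:intro}
\omega^G_p(M)=\inf_{\mu>0}\big(\Up_\mu(M)+\mu p\big)+O(1).
\end{equation}
The error in (\ref{Eq:intro}) is controlled by a boundary depth, which measures the extra area needed to fill a null-homologous family. When a set is cut in two, its depth is at most the area of the cut plus the \emph{maximum} of the depths of the two parts. Repeated bisection thus bounds the depth by a convergent geometric series.

To state the main result, let $M^{reg}$ be the union of the principal orbits and let $\V(q)=\mH^{n+1-l}(G\cdot q)$. The Hsiang-Lawson metric \cite{HL} on $M^{reg}/G$ is $\tilde g=\V^{2/(l-1)}g_{_{M/G}}$. We write $\Vol^G(M)$ for its total volume.

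\begin{theorem}\label{main.thm}
Let $M^{n+1}$ be a closed connected Riemannian manifold, and let a compact Lie group $G$ act on $M$ by isometries with cohomogeneity $l\geq2$. Then there is a constant $C=C(M,G)$ such that, for all $p\geq 2$,
$$\Big|\,\omega^G_p(M)-a(l-1)\Vol^G(M)^{\frac{l-1}{l}}\,p^{\frac1l}\,\Big|\leq C\,p^{\frac1{3l}}(\log p)^{\frac23}.$$
In particular, for every closed connected Riemannian manifold with $n\geq1$,
$$\omega_p(M)=a(n)\Vol(M)^{\frac n{n+1}}p^{\frac1{n+1}}+O\big(p^{\frac1{3(n+1)}}(\log p)^{\frac23}\big).$$
\end{theorem}

Nothing is assumed about the dimension or the non-principal orbits. In the absence of curvature the estimate is much stronger:

\medskip
\noindent{\it {\bf (Theorem \ref{Thm:flat})} If $M^{n+1}$ is closed, connected and flat, then
$$\omega_p(M)=a(n)\Vol(M)^{\frac n{n+1}}p^{\frac1{n+1}}+O(1).$$}

The round two-sphere shows that the remainder need not tend to zero in general. We do not prove that it is bounded for every metric, and we do not know whether the exponent $1/(3l)$ is optimal. That exponent comes only from the approximation of curved pieces by flat ones. Statements which avoid this approximation hold with a bounded error for every metric:

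\medskip
\noindent{\it {\bf (Theorem \ref{Thm:bounded})} Let $M$ and $G$ be as in Theorem \ref{main.thm}. Then:
\begin{itemize}
\item[(i)] the sequence $\omega_p^G(M)$ is at bounded distance from a concave sequence;
\item[(ii)] it changes by a bounded amount if $M$ is cut into finitely many invariant pieces and reassembled by equivariant isometries;
\item[(iii)] if $G$ is finite and acts effectively, then $\omega^G_p(M)=\omega_{|G|p}(M)+O(1)$.
\end{itemize}}
\medskip

Finally, inserting Theorem \ref{main.thm} into the argument of Marques-Neves-Song \cite{MNS} gives a polynomial rate:

\medskip
\noindent{\it {\bf (Theorem \ref{Thm:equi})} Let $3\leq n+1\leq 7$ and $k\geq2$. There is $\alpha>0$ such that, for large $p$, a smooth metric can be changed by at most $p^{-\alpha}$ in $C^k$ so that an average of minimal hypersurfaces of area $O(p^{1/(n+1)})$ is $p^{-\alpha}$-close to the normalized volume measure.}
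\medskip

Several of our tools come from other subjects. The invariant $\Up_\mu$ is modeled on the Upsilon invariant of knots of Ozsv\'ath-Stipsicz-Szab\'o \cite{OSS}, and the comparison of neighboring slopes in Section \ref{Sec:recover} is in the spirit of \cite{KL}. Boundary depth and orthogonal splittings of filtered complexes come from Floer theory \cite{Ush,UZ}. The chain-level description of sweepouts goes back to Yang \cite{Yang}, and the tiling argument to P\'olya \cite{Pol}. Repeated bisection was used to bound widths in \cite{GL}. For symplectic Weyl laws, bounded remainders were obtained by Edtmair \cite{Edt} with different methods.

\paragraph{Outline}
Section \ref{Sec:prelim} fixes the notation and shows how to subdivide invariant sets. In Section \ref{Sec:ladder} we describe sweepouts by chains and define $\Up_\mu$. Section \ref{Sec:cut} treats cutting and pasting, and Section \ref{Sec:recover} proves (\ref{Eq:intro}). The asymptotics of $\Up_\mu$ and the proof of Theorem \ref{main.thm} are in Section \ref{Sec:asymp}, and the applications are in Section \ref{Sec:app}. Appendix \ref{App:action} constructs charts on the orbit space. Appendix \ref{App:interp} identifies the chain-level widths with the usual ones.

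\section{Preliminary}\label{Sec:prelim}

Throughout, $M$ and $G$ are as in Theorem \ref{main.thm}. The letter $C$ denotes varying constants that depend only on $M$ and $G$. All chains have coefficients in $\mZ_2$.

\subsection{Basic notations}
We use the following notations.
\begin{itemize}
\item[$\bullet$] $\pi:M\to M/G$ is the projection, and $B^G_\rho(q)$ is the open tube of radius $\rho$ around $G\cdot q$.
\item[$\bullet$] $\C(M)$ is the set of $G$-invariant sets of finite perimeter, modulo null sets, with the $L^1$ topology. For $U\in\C(M)$, $\C(U)$ consists of those contained in $U$.
\item[$\bullet$] $U^{(1)}$ and $U^{(0)}$ are the sets of points where $U$ has density $1$ and $0$. The essential boundary is $\pe U=M\setminus(U^{(1)}\cup U^{(0)})$.
\item[$\bullet$] $P(U)=\mH^n(\pe U)$ is the perimeter, and $P_U(\Omega)=\mH^n(\pe\Omega\cap U^{(1)})$ is the relative perimeter of $\Omega\in\C(U)$.
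\end{itemize}
See \cite[Chapter 3]{AFP} for these notions. We have $P_U(U\setminus\Omega)=P_U(\Omega)$ and $P_U(U\cap B)\leq P(B)$. The identity $2P_U(\Omega)=P(\Omega)+P(U\setminus\Omega)-P(U)$ shows that $P_U$ is lower semicontinuous.

A \emph{bisection} of $U$ is a partition $U=U_1\sqcup U_2$ into elements of $\C(U)$ of positive volume. Its \emph{cut area} is $P_U(U_1)$. Since $U^{(1)}$ is the disjoint union of $U_1^{(1)}$, $U_2^{(1)}$ and $U^{(1)}\cap\pe U_1$, every $\Omega\in\C(U)$ satisfies
\begin{equation}\label{Eq:split}
0\leq P_U(\Omega)-P_{U_1}(\Omega\cap U_1)-P_{U_2}(\Omega\cap U_2)\leq P_U(U_1).
\end{equation}

The map $\Omega\mapsto\partial\Omega$ is a double cover from $\C(M)$ onto the space of invariant boundaries with the flat topology, and the class $\bar\lambda$ used to define sweepouts is the class of this cover (see \cite[Section 5]{MN21} and \cite[Section 7]{W22}). So the definition of the widths in \cite{W22} reads as follows.

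\begin{definition}
A \emph{$(G,p)$-sweepout} consists of a finite polyhedron $X$, a double cover $\tilde X\to X$ whose class $\lambda\in H^1(X;\mZ_2)$ has $\lambda^p\neq0$, and a continuous map $\Phi:\tilde X\to\C(M)$ which turns the deck transformation into complementation. It has \emph{no concentration of mass on orbits} if $\mH^n(\pe\Phi(\xi)\cap B^G_r(q))\to0$ as $r\to 0$, uniformly in $\xi$ and $q$. The \emph{$(G,p)$-width} $\omega_p^G(M)$ is the infimum of $\sup_\xi P(\Phi(\xi))$ over the sweepouts with this property.
\end{definition}

One may equivalently take $X$ to be a cubical subcomplex of a cube. For trivial $G$ we get $\omega_p(M)$.

\subsection{Subdivision of $G$-invariant sets}
Let $H$ be a principal isotropy group. Every orbit is the image of $G/H$ under a Lipschitz map with a uniform constant. Hence $\V$ is bounded above, and
\begin{equation}\label{Eq:tube}
\Vol(B^G_\rho(q))\leq C\rho^l\qquad\text{for all } q\in M,\ \rho>0.
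\end{equation}
The space $M/G$ is doubling, because each of its balls is the image of a ball of $M$ of the same radius. Put $\rho_j=2^{-j}\diam M$.

\begin{lemma}\label{Lem:tubes}
Let $N\subset M$ be a Borel set. For each $j\geq1$ there is a finite cover $\B_j$ of $M$ by tubes with radii in $[\rho_j,2\rho_j]$ and $\rho_j$-separated central orbits, such that every $B\in\B_j$ satisfies
$$P(B)\leq \frac{3\Vol(\hat B)}{\rho_j}\leq C\rho_j^{\,l-1},\qquad \mH^n(\pe B\cap N)\leq\frac{3\Vol(N)}{\rho_j}.$$
Here $\hat B$ is the concentric tube of radius $2\rho_j$. A tube of radius at most $4\rho_j$ meets at most $C$ of the sets $\hat B$.
\end{lemma}

\begin{proof}
Take a maximal $\rho_j$-separated family of orbits. By the co-area formula for the distance to an orbit, each of the two bounds involving the factor $3$ fails for at most a third of the radii in $[\rho_j,2\rho_j]$. The remaining statements follow from (\ref{Eq:tube}) and doubling.
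\end{proof}

\begin{definition}
A set $U$ is \emph{$c$-divisible} if, for every $\eta>0$, finitely many successive bisections divide $U$ into pieces of volume at most $\eta$ in such a way that, for each final piece, the cut areas of its ancestors add up to at most $c$.
\end{definition}

\begin{lemma}\label{Lem:divisible}
There is $C_0=C_0(M,G)$ such that any $U\in\C(M)$ contained in a tube of radius $\rho\leq2\diam M$ is $C_0\rho^{l-1}$-divisible. In particular, $M$ is $c_M$-divisible for some $c_M<\infty$.
\end{lemma}

\begin{proof}
Choose $j\geq1$ with $\rho_j\leq\rho\leq4\rho_j$. Cut $U$ successively by the boundedly many tubes of $\B_j$ that meet it. The ancestors of a resulting piece have total cut area at most $C\rho_j^{l-1}$, and the piece lies in a tube of radius at most $4\rho_{j+1}$. Repeat with $\B_{j+1},\B_{j+2},\dots$. The volumes tend to zero by (\ref{Eq:tube}), and $\sum_{i\geq j}\rho_i^{l-1}\leq 2\rho^{l-1}$ because $l\geq2$.
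\end{proof}

Similarly, dyadic bisection shows that a cube of side $s$ in $\R^l$ is $Cs^{l-1}$-divisible.

\section{Ladders and Discounted Widths}\label{Sec:ladder}

Everything in this section and the next, except Proposition \ref{Prop:same}, also applies to bounded sets of finite perimeter in $\R^l$ with the trivial group.

\subsection{Ladders}
Fix $U\in\C(M)$ of positive volume, a finite Boolean algebra $\A\subset\C(U)$ with unit $U$, and a number $\Lambda>0$. Let $C_k=C_k(\A)$ be the $\mZ_2$-vector space whose basis consists of all ordered tuples $(\Omega_0,\dots,\Omega_k)$ of elements of $\A$, with repetitions allowed. We use the following operations:
\begin{itemize}
\item[$\bullet$] the simplicial boundary $\partial$, and the augmentation $\ep:C_0\to\mZ_2$;
\item[$\bullet$] the chain map $\sigma$ which replaces each entry by its complement in $U$;
\item[$\bullet$] the chain map $\tau=1+\sigma$, which satisfies $\tau^2=0$.
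\end{itemize}
No tuple is fixed by $\sigma$. The \emph{energy} of a tuple is
$$E(\Omega_0,\dots,\Omega_k)=\max_iP_U(\Omega_i)+\Lambda\Vol\Big(\bigcup_i\Omega_i\setminus\bigcap_i\Omega_i\Big).$$
We call $\bigcup_i\Omega_i\setminus\bigcap_i\Omega_i$ the \emph{disagreement set}. For large $\Lambda$, the entries of a tuple of bounded energy are close in $L^1$. The energy of a chain is the largest energy of a tuple occurring in it, and $E(0)=-\infty$. The maps $\partial$, $\sigma$ and $\tau$ do not increase $E$.

\begin{definition}
A \emph{ladder of length} $p\leq\infty$ is a sequence $x_k\in C_k(\A)$, indexed by the integers $0\leq k\leq p$, with
$$\ep(x_0)=1,\qquad\partial x_k=\tau x_{k-1}\quad(k\geq1).$$
For $p<\infty$ and $\mu>0$ we define
$$w_p(U)=\sup_{\Lambda}\ \inf_{\A,\,x}\ \max_{k\leq p}E(x_k),\qquad
\Up_\mu(U)=\sup_{\Lambda}\ \inf_{\A,\,x}\ \sup_{k\geq0}\big(E(x_k)-\mu k\big).$$
The first infimum is over ladders of length $p$, and the second is over infinite ladders. We call $\Up_\mu$ the \emph{discounted width}, and put $\Up_\mu(\emptyset)=0$.
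\end{definition}

The model for a ladder is the sequence of hemispheres in $S^0\subset S^1\subset\cdots$. Both suprema over $\Lambda$ are increasing limits, and we are always free to enlarge $\A$. The following proposition is proved in Appendix \ref{App:interp}.

\begin{proposition}\label{Prop:same}
$w_p(M)=\omega_p^G(M)$ for every $p\geq1$.
\end{proposition}

\subsection{First properties}
Clearly $\Up_\mu(U)$ is non-negative and non-increasing in $\mu$. Suppose that $\Omega\mapsto\Omega'$ is a Boolean isomorphism from $\C(U)$ to $\C(U')$ which changes volumes by bounded factors. Since $\Lambda$ is arbitrary, we have
\begin{equation}\label{Eq:compare}
P_{U'}(\Omega')\leq\theta P_U(\Omega)+c\ \text{ for all }\Omega\quad\Longrightarrow\quad\Up_{\theta\mu}(U')\leq\theta\,\Up_\mu(U)+c.
\end{equation}

\begin{lemma}\label{Lem:vanish}
If $U$ is $c$-divisible and $c<\mu$, then $\Up_\mu(U)=0$.
\end{lemma}

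\begin{proof}
Given $\Lambda$, choose $\eta$ with $c+\Lambda\eta\leq\mu$, and divide $U$ into pieces of volume at most $\eta$. Order the pieces lexicographically and remove them one at a time. This gives sets $U=R_0\supset\dots\supset R_m=\emptyset$, and $P_U(R_j)\leq c$ by induction on (\ref{Eq:split}). Let $\A$ be generated by these sets, and define
$$H(\Omega_0,\dots,\Omega_k)=\sum_{j=1}^m\sum_{i=0}^k(\Omega_0\cap R_{j-1},\dots,\Omega_i\cap R_{j-1},\Omega_i\cap R_j,\dots,\Omega_k\cap R_j).$$
Then $E(Hx)\leq E(x)+\mu$. The prism formula gives $\partial H+H\partial=1+\phi$, where $\phi$ replaces every entry by $\emptyset$. Note that $\phi\tau=0$. Put $x_0=(\emptyset)$ and $x_k=H\tau x_{k-1}$. By induction each $\tau x_{k-1}$ is a cycle, so $\partial x_k=\tau x_{k-1}$. This ladder has $E(x_k)\leq\mu k$.
\end{proof}

\section{Cutting and Pasting}\label{Sec:cut}

In this section $\A$, $\Lambda$ and $\mu$ are fixed until Corollary \ref{Cor:additive}.

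\subsection{The complex of ladders and its depth}
On $\K=\K(U)=\prod_{k\geq0}C_k$ we define
$$(Dx)_k=\partial x_{k+1}+\tau x_k,\qquad\ep(x)=\ep(x_0),\qquad\|x\|=\sup_k\big(E(x_k)-\mu k\big).$$
This is an ungraded form of the Tate complex of $\sigma$. We have $D^2=0$, $\ep D=0$ and $\|x+y\|\leq\max(\|x\|,\|y\|)$. In $\K$, the words cycle and boundary refer to $D$. The infinite ladders are exactly the cycles with $\ep=1$. Let $\upsilon(\K)$ be the infimum of $\|\cdot\|$ on them.

\begin{definition}
$\K$ has \emph{depth at most} $\beta$ if every boundary $w$ can be written as $w=Dy$ with $\|y\|\leq\|w\|+\beta-\mu$.
\end{definition}

\begin{lemma}\label{Lem:base}
There is a cycle with $\ep=1$, and every cycle with $\ep=0$ is a boundary. If $\Lambda\Vol(U)\leq\eta\leq\mu$, then $\K(U)$ has depth at most $\eta$.
\end{lemma}

\begin{proof}
Let $H(\Omega_0,\dots,\Omega_k)=(\emptyset,\Omega_0,\dots,\Omega_k)$. Then $\partial Hz=z$ for every reduced $\partial$-cycle $z$, and $E(Hz)\leq E(z)+\Lambda\Vol(U)$. The sequence $x_0=(\emptyset)$, $x_k=H\tau x_{k-1}$ is a ladder.

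Suppose $Dw=0$ and $\ep(w)=0$. Put $y_0=0$ and $y_{k+1}=H(w_k+\tau y_k)$. By induction $w_k+\tau y_k$ is a reduced $\partial$-cycle, so $Dy=w$. Under the last hypothesis, $E(y_{k+1})\leq\max(E(w_k),E(y_k))+\eta$. Another induction gives $E(y_k)-\mu k\leq\|w\|+\eta-\mu$.
\end{proof}

\begin{lemma}\label{Lem:splitting}
There are a cycle $e$ with $\ep(e)=1$ and $\|e\|=\upsilon(\K)$, a linear map $\varphi:\K\to\mZ_2$, and a linear map $h:\K\to\K$, such that
$$\varphi D=0,\qquad Dh+hD=1+e\varphi,\qquad\|x\|\geq\upsilon(\K)\ \text{ whenever }\varphi(x)=1.$$
If $\K$ has depth at most $\beta$, then $\|hx\|\leq\|x\|+\beta-\mu$ for all $x$.
\end{lemma}

\begin{proof}
The energy takes finitely many values. So the finite values of $\|\cdot\|$ form a sequence decreasing to $-\infty$, each quotient $\{\|\cdot\|\leq t\}/\{\|\cdot\|<t\}$ is finite dimensional, and $\|\cdot\|$ induces the product topology.

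It follows that for closed subspaces $A\subset A'$ there is an \emph{orthogonal complement}: a subspace $Q$ with $A'=A\oplus Q$ and $\|a+q\|=\max(\|a\|,\|q\|)$ for $a\in A$, $q\in Q$. Indeed, for each $t$ choose vectors of $A'$ of norm $t$ whose classes in the above quotient form a basis of a complement to the image of $A$ in the image of $A'$. Let $Q$ consist of all finite or infinite sums of these vectors. The decomposition is obtained by repeatedly subtracting leading terms.

The space $Z$ of cycles is closed, and so is the space $B=Z\cap\ker\ep$ of boundaries. Hence there is an orthogonal decomposition $\K=B\oplus\mZ_2e\oplus Q$ with $Z=B\oplus\mZ_2e$. By orthogonality, $\|e\|=\upsilon(\K)$. For $x=b+te+q$, put $\varphi(x)=t$, and let $hx$ be the unique element of $Q$ with $Dhx=b$. The identities follow at once. By orthogonality again, $hx$ has the least norm among all primitives of $b$, and $\|b\|\leq\|x\|$.
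\end{proof}

\subsection{Bisections}
Let $U=U_1\sqcup U_2$ be a bisection with cut area $c$ and with $U_1\in\A$. Let $\A_i$ be the restriction of $\A$ to $U_i$, and put $\K_i=\K(U_i)$. We give the tensor product complex
$$T_*=C_*(\A_1)\otimes C_*(\A_2)$$
the involution $\sigma\otimes\sigma$, the augmentation $\ep\otimes\ep$, and the energy $E(s_1\otimes s_2)=E(s_1)+E(s_2)$ on tensors of tuples. The formulas above then define $\K_T=\prod_kT_k$, its differential $D_T$, its norm, $\upsilon(\K_T)$ and its depth.

\begin{lemma}\label{Lem:EZ}
There are augmentation preserving chain maps $F:C_*(\A)\to T_*$ and $S:T_*\to C_*(\A)$, and a map $K$ of degree one with $\partial K+K\partial=1+SF$, all commuting with the involutions, such that
$$E(Fx)\leq E(x),\qquad E(Sx)\leq E(x)+c,\qquad E(Kx)\leq E(x)+c.$$
\end{lemma}

\begin{proof}
Write $\Omega^i=\Omega\cap U_i$ and $P_i(\Omega)=P_{U_i}(\Omega^i)$. Let $S$ be the shuffle map, with a pair $(A,B)\in\A_1\times\A_2$ identified with $A\cup B$. Its bound follows from (\ref{Eq:split}) and the additivity of volume.

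To define $F$, first sort a tuple so that $P_1(\Omega_0)\leq\dots\leq P_1(\Omega_k)$, keeping entries with equal $P_1$ in their original order. Sorting commutes with $\sigma$ and with the deletion of an entry, so it is a chain map over $\mZ_2$. Then apply the Alexander-Whitney map
$$(\Omega_0,\dots,\Omega_k)\longmapsto\sum_{j=0}^k(\Omega^1_0,\dots,\Omega^1_j)\otimes(\Omega^2_j,\dots,\Omega^2_k).$$
For $i\leq j\leq m$, the sorting and (\ref{Eq:split}) give
\begin{equation}\label{Eq:sort}
P_1(\Omega_i)+P_2(\Omega_m)\leq P_1(\Omega_m)+P_2(\Omega_m)\leq P_U(\Omega_m).
\end{equation}
The disagreement sets of the two factors are disjoint subsets of that of the original tuple. Hence $E(Fx)\leq E(x)$.

For a tuple $s$, let $\Gamma(s)\subset C_*(\A)$ be spanned by all tuples with entries in
$$\{\Omega_i^1\cup\Omega_m^2:\ \Omega_i,\Omega_m\text{ are entries of }s,\ P_1(\Omega_i)\leq P_1(\Omega_m)\}.$$
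This subcomplex is acyclic. It contains $s$, $SFs$, and $\Gamma(s')$ for each face $s'$ of $s$. Also $\Gamma(\sigma s)=\sigma\Gamma(s)$. By (\ref{Eq:split}) and (\ref{Eq:sort}), all its chains have energy at most $E(s)+c$. By induction on the degree, choose $Ks\in\Gamma(s)$ with $\partial Ks=s+SFs+K\partial s$ for one tuple in each pair $\{s,\sigma s\}$, and put $K\sigma s=\sigma Ks$.
\end{proof}

\begin{lemma}\label{Lem:product}
We have $\upsilon(\K_T)=\upsilon(\K_1)+\upsilon(\K_2)$. If $\K_1$ and $\K_2$ have depth at most $\beta$, then so does $\K_T$.
\end{lemma}

\begin{proof}
Define $J(x\otimes y)=x\otimes\sigma^iy$ for $x\in C_i(\A_1)$. This involution of $\K_T$ preserves the norm and the augmentation. Both $D_TJ(x\otimes y)$ and $J(Dx\otimes\sigma y+x\otimes Dy)$ are equal to
$$\partial x\otimes\sigma^iy+x\otimes\sigma^i\partial y+x\otimes\sigma^iy+\sigma x\otimes\sigma^{i+1}y.$$
So we may replace $D_T$ by $D'=D\otimes\sigma+1\otimes D$.

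An element of $\K_T$ is a formal sum $w=\sum_sw_s\otimes s$ over the tuples $s$ of $\A_2$, with $w_s\in\K_1$, and $\|w\|=\sup_s(\|w_s\|+\|s\|)$. Let $e,\varphi,h$ be given by Lemma \ref{Lem:splitting} for $\K_1$, and let $\varphi$ and $h$ act on the coefficients $w_s$. Since $D\sigma=\sigma D$, we have
$$D'(h\otimes\sigma)+(h\otimes\sigma)D'=1+e\varphi\otimes1,\qquad(\varphi\otimes1)D'=D(\varphi\otimes1).$$
Therefore any $D'$-cycle $w$ can be written as
\begin{equation}\label{Eq:decomp}
w=D'(h\otimes\sigma)w+e\otimes w',\qquad w'=(\varphi\otimes1)w\in\K_2.
\end{equation}
Here $Dw'=0$, $\ep(w')=\ep(w)$ and $\|w'\|\leq\|w\|-\upsilon(\K_1)$.

If $\ep(w)=1$, this gives $\|w\|\geq\upsilon(\K_1)+\upsilon(\K_2)$. Equality holds for the tensor product of two optimal cycles.

If $w$ is a boundary, then $\ep(w')=0$. So $w'=Dy'$ with $\|y'\|\leq\|w'\|+\beta-\mu$. By (\ref{Eq:decomp}), $(h\otimes\sigma)w+e\otimes y'$ is a primitive of $w$, and both of its terms have norm at most $\|w\|+\beta-\mu$.
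\end{proof}

\begin{proposition}\label{Prop:cut}
We have $0\leq\upsilon(\K(U))-\upsilon(\K_1)-\upsilon(\K_2)\leq c$. If $\K_1$ and $\K_2$ have depth at most $\beta$, then $\K(U)$ has depth at most $\beta+c$.
\end{proposition}

\begin{proof}
The maps $F$ and $S$ commute with the differentials of $\K(U)$ and $\K_T$, and $DK+KD=1+SF$. They raise the norm by at most $0$ and $c$ respectively. The map $K$ raises it by at most $c-\mu$, because it raises the degree. The first statement now follows from Lemma \ref{Lem:product}.

If $w\in\K(U)$ is a boundary, then so is $Fw$. Write $Fw=D_Ty$ with $\|y\|\leq\|w\|+\beta-\mu$. Then $Sy+Kw$ is a primitive of $w$ of norm at most $\|w\|+\beta+c-\mu$.
\end{proof}

Taking the infimum over $\A$ and letting $\Lambda\to\infty$, we obtain two-sided bracketing.

\begin{corollary}\label{Cor:additive}
For every bisection $U=U_1\sqcup U_2$ and every $\mu>0$,
$$\Up_\mu(U_1)+\Up_\mu(U_2)\leq\Up_\mu(U)\leq\Up_\mu(U_1)+\Up_\mu(U_2)+P_U(U_1).$$
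In particular, $\Up_\mu$ is monotone under inclusion. If $U\subset B_1\cup\dots\cup B_m$, then
\begin{equation}\label{Eq:cover}
\Up_\mu(U)\leq\sum_{i=1}^m\big(\Up_\mu(U\cap B_i)+P(B_i)\big).
\end{equation}
\end{corollary}

By (\ref{Eq:cover}) and Lemmas \ref{Lem:divisible} and \ref{Lem:vanish}, $\Up_\mu(U)$ is always finite.

\begin{corollary}[Bounded depth]\label{Cor:depth}
Given $\Lambda$ and $\mu_0>0$, every finite algebra in $\C(M)$ can be enlarged so that $\K(M)$ has depth at most $c_M+\mu_0$ for all $\mu\geq\mu_0$.
\end{corollary}

\begin{proof}
Adjoin the pieces of a subdivision given by Lemma \ref{Lem:divisible} with volumes at most $\mu_0/\Lambda$. By Lemma \ref{Lem:base}, each final piece has depth at most $\mu_0$. Apply Proposition \ref{Prop:cut} to the bisections in reverse order. At each step the bound for the depth is the cut area plus the larger of the two previous bounds.
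\end{proof}

\section{Recovering the $(G,p)$-Widths}\label{Sec:recover}

\begin{theorem}\label{Thm:duality}
Let $\hat\omega^G_p(M)=\inf_{\mu>0}\big(\Up_\mu(M)+\mu p\big)$. Then, for all $p\geq1$,
$$\hat\omega_p^G(M)-c_M\leq\omega^G_p(M)\leq\hat\omega^G_p(M).$$
\end{theorem}

\begin{proof}
By Proposition \ref{Prop:same} we may work with $w_p(M)$. The upper bound follows by truncating infinite ladders.

For the lower bound, fix $\omega>w_p(M)$ and $\eta>0$. Put
$$\mu_0=\frac{\eta}{p+1},\qquad L=\omega+c_M+2\eta.$$
Given $\Lambda$, choose a ladder $x_0,\dots,x_p$ with energies at most $\omega$, and enlarge its algebra as in Corollary \ref{Cor:depth}. We write $\|\cdot\|_\mu$ to display the dependence of the norm on $\mu$. Let $x=(x_0,\dots,x_p,0,\dots)\in\K(M)$ and $w=Dx$. The only possibly non-zero component of $w$ is $w_p=\tau x_p$. Hence
$$\|w\|_\mu\leq\omega-\mu p\qquad\text{for every }\mu>0.$$

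For $i\in\mZ_2$, let $I_i$ be the set of $\mu\in[\mu_0,\infty)$ for which there is $y\in\K(M)$ with
$$Dy=w,\qquad\ep(y)=i,\qquad\|y\|_\mu<L-\mu(p+1).$$
These two sets have the following properties.
\begin{itemize}
\item[$\bullet$] They cover $[\mu_0,\infty)$. Indeed, by Corollary \ref{Cor:depth}, $w$ has a primitive of norm at most $\omega-\mu p+c_M+\mu_0-\mu$.
\item[$\bullet$] They are relatively open. Indeed, for $y\neq0$ the function $\mu\mapsto\|y\|_\mu$ is finite and convex on $(0,\infty)$, hence continuous.
\item[$\bullet$] We have $\mu_0\in I_1$, as shown by $y=x$.
\item[$\bullet$] No $\mu\geq L/(p+1)$ lies in $I_1$, since $\ep(y)=1$ implies $\|y\|_\mu\geq E(y_0)\geq0$.
\end{itemize}
By connectedness there is $\mu_\Lambda\in I_0\cap I_1$, and $\mu_0\leq\mu_\Lambda\leq L/(p+1)$. The sum of the two corresponding primitives is a cycle with $\ep=1$. It is therefore an infinite ladder $z$, and
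$$\|z\|_{\mu_\Lambda}<L-\mu_\Lambda(p+1).$$

Let $\Lambda\to\infty$ along a sequence for which $\mu_\Lambda\to\mu_*>0$. The norm of a ladder does not increase when $\mu$ is increased or $\Lambda$ is decreased. So $\Up_\mu(M)\leq L-\mu_*(p+1)$ for every $\mu>\mu_*$. This gives $\hat\omega^G_p(M)\leq L$. Finally, let $\eta\to0$ and $\omega\to w_p(M)$.
\end{proof}

\section{Asymptotics of the Discounted Widths}\label{Sec:asymp}

In this section we write $\mu=b^{l-1}$. Thus $b$ is the length scale at which a cut has area comparable to $\mu$.

\subsection{Euclidean domains}
Let $|U|$ denote the volume of $U\subset\R^l$.

\begin{lemma}\label{Lem:tile}
There is a constant $\kappa=\kappa(l)\geq0$ such that, for every $b>0$ and every polytope $F$ whose congruent copies tile $\R^l$,
$$\frac{\kappa|F|}{b}-P(F)\leq\Up_\mu(F)\leq\frac{\kappa|F|}b.$$
\end{lemma}

\begin{proof}
Let $Q_R$ be a cube of side $R$. The number of tiles contained in $Q_R$ and the number of tiles meeting $Q_R$ are both asymptotic to $R^l/|F|$. So Corollary \ref{Cor:additive} gives
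$$\frac{\Up_\mu(F)}{|F|}\leq\liminf_{R\to\infty}\frac{\Up_\mu(Q_R)}{R^l}\leq\limsup_{R\to\infty}\frac{\Up_\mu(Q_R)}{R^l}\leq\frac{\Up_\mu(F)+P(F)}{|F|}<\infty.$$
Taking $F=Q_s$ with $s\to\infty$ shows that the limit $f(\mu)$ exists. Applying (\ref{Eq:compare}) to dilations gives $f(s^{l-1}\mu)=f(\mu)/s$. Hence $f(\mu)=\kappa/b$ with $\kappa=f(1)$.
\end{proof}

For $W>0$, elementary calculus gives
\begin{equation}\label{Eq:legendre}
\inf_{b>0}\Big(\frac{\kappa W}b+b^{l-1}p\Big)=l\Big(\frac\kappa{l-1}\Big)^{\frac{l-1}l}W^{\frac{l-1}l}p^{\frac1l}.
\end{equation}

\begin{theorem}\label{Thm:flat}
If $M^{n+1}$ is closed, connected and flat, then
$$\sup_p\Big|\omega_p(M)-a(n)\Vol(M)^{\frac n{n+1}}p^{\frac1{n+1}}\Big|<\infty.$$
Moreover, $a(l-1)=l(\kappa/(l-1))^{(l-1)/l}$ for every $l\geq 2$. In particular, $\kappa>0$.
\end{theorem}

\begin{proof}
Here $G$ is trivial and $l=n+1$. Let $F$ be a Dirichlet polytope for the deck group of $\R^l\to M$. Subsets of $M$ correspond to subsets of $F$, and their perimeters differ from $P_F$ by a number in $[0,P(F)]$. By (\ref{Eq:compare}) and Lemma \ref{Lem:tile},
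$$|\Up_\mu(M)-\kappa\Vol(M)/b|\leq P(F)\qquad\text{for all }b>0.$$
By Theorem \ref{Thm:duality}, $\omega_p(M)$ differs from (\ref{Eq:legendre}), with $W=\Vol(M)$, by at most $P(F)+c_M$. Comparison with (\ref{Eq:LMN}) identifies the constant.
\end{proof}

\begin{lemma}\label{Lem:whitney}
Let $U\subset\R^l$ have diameter at most $d$. Suppose that, for each $t\in(0,d]$, $\partial U$ is covered by at most $A(d/t)^{l-1}$ balls of radius $t$. Then
$$\big|\Up_\mu(U)-\kappa|U|/b\big|\leq C(A,l)\,d^{\,l-1}\log(2+d/b).$$
\end{lemma}

\begin{proof}
If $d<b$, then by monotonicity and Lemma \ref{Lem:tile} both terms lie between $0$ and $\kappa d^l/b\leq\kappa d^{l-1}$.

Suppose $d\geq b$. Among the dyadic cubes of sides $b,2b,4b,\dots$, take the maximal ones contained in $U$. Those of side $s$ lie within distance $Cs$ of $\partial U$, so their number is at most $C(d/s)^{l-1}$. Thus the sum of all their perimeters is at most $Cd^{l-1}\log(2+d/b)$. The rest of $U$ is covered by at most $C(d/b)^{l-1}$ cubes $Q$ of side $b$, each with $\kappa|Q|/b+P(Q)\leq Cb^{l-1}$. Apply Lemma \ref{Lem:tile} to each cube. The lower bound follows from superadditivity, and the upper bound from (\ref{Eq:cover}).
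\end{proof}

\subsection{$G$-manifolds}
Let $\delta(q)=\min\{1,\dist(q,M\setminus M^{reg})\}$, with $\delta\equiv1$ if all orbits are principal. By Lemma \ref{Lem:chart}, the orbit space has bounded geometry at the scale $\delta(q)$ around $\pi(q)$, and
\begin{equation}\label{Eq:sing}
\Vol\{\delta<s\}\leq Cs\qquad(0<s\leq1).
\end{equation}

\begin{proposition}\label{Prop:bulk}
For all sufficiently small $b$,
$$\Big|\Up_\mu(M)-\frac{\kappa\Vol^G(M)}{b}\Big|\leq Cb^{-\frac13}|\log b|^{\frac23}.$$
\end{proposition}

\begin{proof}
\noindent{\bf Step 1.} We first choose a partition. Put
$$\gamma=|\log b|,\qquad r(q)=(b\gamma)^{1/3}\delta(q)^{2/3},\qquad M_1=\{\delta\geq K_0b\gamma\},$$
where $K_0=K_0(M,G)$ is large. On $M_1$ we have $r\leq K_0^{-1/3}\delta$. So $r$ and $\delta$ vary by factors close to $1$ over distances comparable to $r$.

Choose a maximal family of disjoint tubes $T_i=B^G_{r_i}(q_i)$ with $q_i\in M_1$ and $r_i=r(q_i)$. Write $\delta_i=\delta(q_i)$. The tubes $B^G_{3r_i}(q_i)$ cover $M_1$. In the chart of Lemma \ref{Lem:chart} centered at $\pi(q_i)$, take a coordinate ball whose preimage $B_i\subset M$ satisfies
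$$B^G_{3r_i}(q_i)\subset B_i\subset B^G_{Cr_i}(q_i).$$
By doubling, each $B_i$ meets at most $C$ others, and these have comparable radii. Define
$$U_i=B_i\setminus\bigcup_{j<i}B_j\quad(i\geq1),\qquad U_0=M\setminus\bigcup_{i\geq1}B_i.$$
Lemma \ref{Lem:chart} gives $\Vol(T_i)\geq C^{-1}\V(q_i)r_i^l$ and $P(B_i)\leq C\Vol(T_i)/r_i$. By Corollary \ref{Cor:additive},
\begin{equation}\label{Eq:pieces}
0\leq\Up_\mu(M)-\sum_{i\geq0}\Up_\mu(U_i)\leq C\sum_{i\geq1}\frac{\Vol(T_i)}{r_i}.
\end{equation}
Let $W_i$ be the $\tilde g$-volume of $\pi(U_i\cap M^{reg})$. Then $\sum_{i\geq0}W_i=\Vol^G(M)$, and
$$W_i=\int_{U_i}\V^{1/(l-1)}\leq C\Vol(U_i).$$

\noindent{\bf Step 2.} Let $i\geq1$. Over the chart, $\pi$ is a fiber bundle and a Riemannian submersion. By the co-area formula, $\C(U_i)$ corresponds to the finite perimeter subsets of $\pi(U_i)$, and $P_{U_i}$ corresponds to their relative perimeter for $\tilde g$.

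A linear and a quadratic change of coordinates make $\tilde g$ Euclidean to first order at $\pi(q_i)$. By the $C^2$ bounds of Lemma \ref{Lem:chart}, $\tilde g$ is then within a factor $1+C(r_i/\delta_i)^2$ of the Euclidean metric on $\pi(B_i)$. In these coordinates $\pi(U_i)$ has diameter at most $d_i=C\V(q_i)^{1/(l-1)}r_i$. Its boundary lies in boundedly many images of the unit sphere under $Cd_i$-Lipschitz maps. So Lemma \ref{Lem:whitney} applies with $A\leq C$. Together with (\ref{Eq:compare}), used in both directions, it gives
\begin{equation}\label{Eq:piece}
\Big|\Up_\mu(U_i)-\frac{\kappa W_i}b\Big|\leq C\frac{r_i^2}{\delta_i^2}\,\frac{W_i}b+Cd_i^{\,l-1}\gamma
\leq C\Vol(T_i)\Big(\frac{r_i^2}{b\,\delta_i^2}+\frac\gamma{r_i}\Big).
\end{equation}
Both terms in the last bracket are equal to $b^{-1/3}\gamma^{2/3}\delta_i^{-2/3}$. Since the $T_i$ are disjoint, the right side of (\ref{Eq:pieces}) and the sum of the right sides of (\ref{Eq:piece}) are at most
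$$Cb^{-1/3}\gamma^{2/3}\int_M\delta^{-2/3}.$$
This integral is finite by (\ref{Eq:sing}).

\noindent{\bf Step 3.} It remains to treat $U_0\subset\{\delta<K_0b\gamma\}$. By (\ref{Eq:sing}), $W_0/b\leq C\gamma$. Let $j$ be the first index with $C_0(2\rho_j)^{l-1}<\mu$, so that $\rho_j$ is comparable to $b$. By Lemmas \ref{Lem:divisible} and \ref{Lem:vanish}, $\Up_\mu(U_0\cap B)=0$ for all $B\in\B_j$. Apply (\ref{Eq:cover}) to the tubes of $\B_j$ that meet $U_0$. Lemma \ref{Lem:tubes} and (\ref{Eq:sing}) give
$$\Up_\mu(U_0)\leq Cb^{-1}\Vol\{\delta<K_0b\gamma+Cb\}\leq C\gamma.$$
Adding the estimates finishes the proof.
\end{proof}

\subsection{Proof of Main Theorem \ref{main.thm}}

\begin{proof}
It suffices to consider large $p$. Let $W=\Vol^G(M)$, and let $m_p$ be the value (\ref{Eq:legendre}). By Theorem \ref{Thm:flat}, $m_p$ is the main term in Theorem \ref{main.thm}. It is attained at a scale $b_p$ which is a constant multiple of $p^{-1/l}$. Put $e_p=p^{1/(3l)}(\log p)^{2/3}$.

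Taking $b=b_p$ in Proposition \ref{Prop:bulk} gives $\hat\omega^G_p(M)\leq m_p+Ce_p$. For the opposite bound, fix a large constant $K_1$ and consider three ranges of $b$.
\begin{itemize}
\item[$\bullet$] If $b\geq K_1b_p$, then $\Up_\mu(M)+\mu p\geq b^{l-1}p\geq m_p$.
\item[$\bullet$] If $b\leq b_p/K_1$, then $\Up_\mu(M)\geq\kappa W/(2b)\geq m_p$ by Proposition \ref{Prop:bulk}.
\item[$\bullet$] In the remaining range, Proposition \ref{Prop:bulk} gives $\Up_\mu(M)+\mu p\geq m_p-Ce_p$.
\end{itemize}
Thus $|\hat\omega_p^G(M)-m_p|\leq Ce_p$, and Theorem \ref{Thm:duality} completes the proof.
\end{proof}

When $G$ is trivial, all the constants in this proof depend only on a fixed finite atlas of $M$ and on $C^2$ bounds for the metric and its inverse in that atlas. We use this uniformity in Theorem \ref{Thm:equi}.

\section{Applications}\label{Sec:app}

\subsection{Bounded errors for arbitrary metrics}

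\begin{theorem}\label{Thm:bounded}
Let $M$ and $G$ be as in Theorem \ref{main.thm}.
\begin{itemize}
\item[(i)] The sequence $\omega^G_p(M)$ is at bounded distance from a concave sequence.
\item[(ii)] Let $M'$ be another such $G$-manifold. Suppose that $M=\bigsqcup_{i=1}^mU_i$ and $M'=\bigsqcup_{i=1}^mU_i'$ with $U_i\in\C(M)$, where $U_i'$ is the image of $U_i$ under an equivariant isometry defined near the closure of $U_i$. Then $\sup_p|\omega^G_p(M)-\omega^G_p(M')|<\infty$.
\item[(iii)] If $G$ is finite and acts effectively, then $\sup_p|\omega^G_p(M)-\omega_{|G|p}(M)|<\infty$.
\end{itemize}
\end{theorem}

\begin{proof}
(i) The sequence $\hat\omega^G_p(M)$ is an infimum of affine functions of $p$. Apply Theorem \ref{Thm:duality}.

(ii) By Corollary \ref{Cor:additive}, both $\Up_\mu(M)$ and $\Up_\mu(M')$ differ from $\sum_i\Up_\mu(U_i)$ by at most $\sum_iP(U_i)$. This bound is independent of $\mu$, so Theorem \ref{Thm:duality} applies again.

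(iii) Write $\Up^G_\mu$ and $\Up^1_\mu$ for the discounted widths defined with $G$ and with the trivial group. A smooth equivariant triangulation \cite{Ill} gives a set $F$ of finite perimeter whose translates partition $M$ up to a null set. The invariant sets are the sets $G\cdot\Omega$ with $\Omega\subset F$, and
$$|G|P_F(\Omega)\leq P(G\cdot\Omega)\leq|G|\big(P_F(\Omega)+P(F)\big).$$
By (\ref{Eq:compare}) and Corollary \ref{Cor:additive}, uniformly in $\mu$,
$$\Up^G_{|G|\mu}(M)=|G|\,\Up^1_\mu(F)+O(1)=\Up^1_\mu(M)+O(1).$$
Add $|G|\mu p$, take the infimum over $\mu$, and use Theorem \ref{Thm:duality}.
\end{proof}

For example, any two closed hyperbolic surfaces of the same area satisfy the hypothesis of (ii), by the hyperbolic Bolyai-Gerwien theorem.

\subsection{A rate of equidistribution}

\begin{theorem}\label{Thm:equi}
Let $3\leq n+1\leq7$ and $k\geq2$. There is $\alpha=\alpha(n,k)>0$ with the following property. For every smooth metric $g$ on a closed connected manifold $M^{n+1}$ and all sufficiently large $p$, there are
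\begin{itemize}
\item[$\bullet$] a $C^k$ metric $g'$ with $\|g'-g\|_{C^k}\leq p^{-\alpha}$;
\item[$\bullet$] a convex combination $\nu$ of the normalized area measures of finitely many closed embedded $g'$-minimal hypersurfaces, each of area at most $C(g)p^{1/(n+1)}$,
\end{itemize}
such that every Lipschitz function $\phi$ satisfies
$$\Big|\int\phi\,d\nu-\frac1{\Vol(M,g')}\int_M\phi\,dv_{g'}\Big|\leq p^{-\alpha}\Lip(\phi).$$
\end{theorem}

\begin{proof}
We follow \cite{MNS}. Put $\epsilon=p^{-1/(2(n+1))}$ and $R=p^{\theta}$, where $\theta=\theta(n,k)>0$ is so small that $R^{k+n+1}\sqrt\epsilon\leq p^{-\theta}$. Let $\phi_1,\dots,\phi_N$ be an orthonormal basis of Laplace eigenfunctions of $g$ with eigenvalues in $(0,R^2]$. For $t\in\R^N$, let $g_t=\exp(2\sum_it_i\phi_i)g$. By the Sobolev inequality, $\|g_t-g\|_{C^k}\leq Cp^{-\theta}$ on the ball $|t|\leq2\sqrt\epsilon$.

By \cite[Lemma 2]{MNS}, this family has an arbitrarily small perturbation $g'_t$, through metrics of any prescribed high finite regularity, with the following property. For almost every $t$, the function $\omega_p(g'_t)$ is differentiable at $t$. Its value and its derivative there are those of the area of a disjoint union of closed embedded $g'_t$-minimal hypersurfaces, counted with multiplicities, whose indices add up to at most $p$. Let $\nu_t$ be the normalized area measure of this union, and let $m_t$ be the normalized volume measure of $g'_t$.

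Consider the Lipschitz function
$$f(t)=\log\frac{\omega_p(g'_t)}{a(n)\Vol(M,g'_t)^{\frac n{n+1}}p^{\frac1{n+1}}}.$$
Theorem \ref{main.thm} holds uniformly for the metrics $g_t$ on the ball. So $|f|\leq\epsilon$ there, provided that $p$ is large and the perturbation is small enough. Almost everywhere, $\partial_if(t)=n\int\phi_i\,d(\nu_t-m_t)$, up to an error which tends to zero with the perturbation.

The function $f(t)+|t|^2$ attains its minimum on the ball at an interior point $t_*$. By \cite[Theorem 2.5.1]{Cla}, $-2t_*$ is a finite convex combination of limits of gradients $\nabla f(t_j)$, where $t_j\to t_*$ within the above set of full measure. By Sharp's compactness theorem \cite{Sha}, the corresponding hypersurfaces subconverge to closed embedded minimal hypersurfaces for $g'=g'_{t_*}$, of total area $\omega_p(g')$ counted with multiplicities. We obtain a measure $\nu$ of the required form with
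$$\sum_{i=1}^N\Big(\int\phi_i\,d(\nu-m_{t_*})\Big)^2\leq C\epsilon.$$

Now let $\phi$ have mean zero for $g$ and $\Lip(\phi)\leq1$. Let $\psi$ be the projection of $e^{\Delta/R}\phi$ to the span of the $\phi_i$. Then $\|\psi\|_{L^2}\leq C$ and $\|\phi-\psi\|_{L^\infty}\leq CR^{-1/2}$. Hence
$$\Big|\int\phi\,d(\nu-m_{t_*})\Big|\leq C(\sqrt\epsilon+R^{-1/2}),$$
and we may take $\alpha=\theta/3$.
\end{proof}

\appendix

\section{Charts on the Orbit Space}\label{App:action}

We use the slice theorem and the principal orbit theorem; see \cite{Bre}.

\begin{lemma}\label{Lem:chart}
For each $q\in M^{reg}$ there is a diffeomorphism $\psi$ from the unit ball of $\R^l$ onto an open subset of $M^{reg}/G$, with $\psi(0)=\pi(q)$, such that the metric $\delta(q)^{-2}\psi^*g_{_{M/G}}$, the function $(\V\circ\psi)/\V(q)$, and their inverses are bounded in $C^2$ by a constant independent of $q$. Moreover, (\ref{Eq:sing}) holds.
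\end{lemma}

\begin{proof}
For a smooth action of a compact Lie group, call a point \emph{regular} if its slice representation is trivial. On $M$ these are the points of $M^{reg}$. Define $\delta$ using the distance to the non-regular set. A chart with the stated bounds at some scale $\delta'\geq C^{-1}\delta(q)$ gives one at the scale $\delta(q)$, after restriction and rescaling. By compactness, the first assertion follows from the next claim.

\begin{claim}
Let a compact Lie group $H$ act smoothly on a manifold $N$, and let $y\in N$. Consider a family of pairs $(g,u)$, each consisting of an invariant metric and a positive invariant function. Assume that $g$, $u$ and their inverses are locally uniformly bounded together with all derivatives. Then the first assertion of the lemma holds at the regular points near $y$, uniformly in the family, with $u\V$ in place of $\V$.
\end{claim}

We argue by induction on the isotropy group $L=H_y$, ordered first by dimension and then by the number of components. The claim is clear if $y$ is regular, since the quotient map is then a smooth bundle near $y$.

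Otherwise, a neighborhood of the orbit of $y$ has the form $H\times_LY$, where $Y$ is a ball in a non-trivial orthogonal representation of $L$. Let $\mathfrak m$ be an $L$-invariant complement to the Lie algebra of $L$ in that of $H$, with an invariant inner product. For $z\in Y$ we have $T_zN=T_zY\oplus\mathfrak m\cdot z$. Give $T_zY$ the quotient metric $g'$ of $T_zN/(\mathfrak m\cdot z)$. Let $J(z)$ be the Jacobian of the map $\mathfrak m\to\mathfrak m\cdot z$. Then $g$ and $g'$ induce the same metric on the regular part of $Y/L$. Furthermore, the $g$-volume of $H\cdot z$ is a constant times $J(z)$ times the $g'$-volume of $L\cdot z$. We may thus replace $(H,N,g,u)$ by $(L,Y,g',u')$, with $u'=uJ$.

Split the representation as $Y_0\oplus Y_1$, where $Y_0$ is the fixed subspace. The points of $Y_0$ are not regular. For a regular point $z=(z_0,z_1)$ near $0$, put $s=|z_1|>0$, and consider the equivariant map
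$$\iota_z(v_0,v_1)=(z_0+sv_0,\,sv_1)\qquad\text{on}\quad N'=\{|v_0|<2,\ \tfrac12<|v_1|<2\}.$$
The pairs $(s^{-2}\iota_z^*g',\iota_z^*u')$ form a family on $N'$ with the required bounds. Every isotropy group in $N'$ is a proper subgroup of $L$. By induction and compactness, the claim holds uniformly on $\{v_0=0,\ |v_1|=1\}$. This set contains $v=\iota_z^{-1}(z)$.

Let $\delta'(v)$ be the function $\delta$ of $N'$ at $v$. Since $z$ is at distance $s$ from $Y_0$, we have $\delta(z)\leq Cs\,\delta'(v)$. Rescaling multiplies all regular orbit volumes by the same constant. So $\iota_z$ carries the chart at $v$ to the required chart at $z$. This proves the claim.

Finally, in each slice the non-regular set is semialgebraic and nowhere dense. It therefore lies in a real algebraic hypersurface, and its $s$-neighborhood in a bounded region has volume $O(s)$ by \cite{Won}. Covering $M$ by finitely many slice neighborhoods gives (\ref{Eq:sing}).
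\end{proof}

\section{An Interpolation Lemma}\label{App:interp}

We prove Proposition \ref{Prop:same}. The first lemma provides a path which passes through a given small set with small area.

\begin{lemma}\label{Lem:path}
For every $\eta>0$ there is $v>0$ with the following property. If $N\subset M$ is a Borel set with $\Vol(N)\leq v$, then there is a continuous path $R_t\in\C(M)$, $t\in[0,1]$, from $\emptyset$ to $M$, with no concentration of mass on orbits, such that $\mH^n(\pe R_t\cap N)\leq\eta$ for all $t$.
\end{lemma}

\begin{proof}
Take the covers $\B_j$ of Lemma \ref{Lem:tubes} for this $N$. A \emph{$j$-cell} is an atom of the algebra generated by $\B_1\cup\dots\cup\B_j$. Order the cells lexicographically. Let $R_t^j$ be the largest initial union of $j$-cells with volume at most $t\Vol(M)$, and put $R_t=\bigcup_jR_t^j$. These sets increase with $t$ and have volume $t\Vol(M)$, so the path is continuous.

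For each $j$, $R_t$ is the union of some $j$-cells and a subset of one further $j$-cell $Q$. Summing the cut areas as in Lemma \ref{Lem:divisible} and using lower semicontinuity, we get $P_Q(R_t\cap Q)\leq C\rho_j^{l-1}$. Let $Z_j$ be the union of the essential boundaries of the tubes in $\B_1\cup\dots\cup\B_j$. Then
$$\mH^n(\pe R_t\setminus Z_j)\leq C\rho_j^{\,l-1}\qquad\text{for all }t\text{ and }j.$$

The set $Z_j$ has finite $\mH^n$-measure, and orbits are $\mH^n$-null because $l\geq2$. By compactness, the measure of $Z_j$ in tubes of radius $r$ tends to zero uniformly as $r\to0$. So the path has no concentration of mass on orbits.

Finally, $\mH^n(Z_j\cap N)\leq C_j\Vol(N)$, with $C_j$ independent of $N$. Choose first $j$ and then $v$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:same}]
Let $\tilde X\to X$ be a double cover with class $\lambda$, and let $\sigma$ be its deck transformation. The sequence
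$$0\to C_*(X)\to C_*(\tilde X)\to C_*(X)\to0$$
is exact, and its connecting map is the cap product with $\lambda$. In particular, $\ker\tau=\operatorname{im}\tau$ on $C_*(\tilde X)$. So any lift $x_p$ of a $p$-cycle $z$ of $X$ extends to a sequence with $\partial x_k=\tau x_{k-1}$, and every such sequence has $\ep(x_0)=\langle\lambda^p,z\rangle$. Hence $\lambda^p\neq0$ if and only if $\tilde X$ carries a ladder of length $p$. This holds for both simplicial and singular chains.

\noindent{\bf Step 1.} We show that $w_p(M)\leq\omega^G_p(M)$. Let $\Phi$ be a $(G,p)$-sweepout, and fix $\Lambda$. Triangulate $X$ finely and order its vertices. Each simplex of $\tilde X$ then gives the tuple of values of $\Phi$ at its vertices. This defines an equivariant chain map. By uniform continuity, the disagreement sets of the tuples of degree at most $p$ have arbitrarily small volume. The image of a ladder of $\tilde X$ is thus a ladder whose energies exceed $\sup P(\Phi)$ by an arbitrarily small amount.

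\noindent{\bf Step 2.} We show that $\omega^G_p(M)\leq w_p(M)$. Fix $L>w_p(M)$ and $\eta>0$, and take $v<\Vol(M)$ as in Lemma \ref{Lem:path}. With $\Lambda=L/v$, choose a ladder of length $p$ with energies at most $L$. Its tuples, their complements and their faces span a simplicial complex $\tilde X$ of dimension at most $p$, whose vertices are sets of perimeter at most $L$.

For a simplex $s$, let $I_s$ and $J_s$ be the intersection and the union of its vertices. Then $\Vol(J_s\setminus I_s)\leq v$. In particular, no simplex contains a set together with its complement, so $\sigma$ acts freely on $\tilde X$. The ladder shows that $\lambda^p\neq0$ on $X=\tilde X/\sigma$.

We extend the tautological map on the vertices to a continuous equivariant map $\Phi$, by induction on the skeleta. On each $k$-simplex $s$ we shall have
\begin{equation}\label{Eq:induct}
I_s\subset\Phi\subset J_s,\qquad P(\Phi)\leq L+2k\eta.
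\end{equation}
Let $A$ minimize the perimeter among the invariant sets between $I_s$ and $J_s$. Let $R_t$ be the path of Lemma \ref{Lem:path} for $N=M\setminus(I_s^{(1)}\cup J_s^{(0)})$, which has volume at most $v$. For any $\Omega\in\C(M)$ between $I_s$ and $J_s$, put
$$\Omega_t=(A\cap R_t)\cup(\Omega\setminus R_t),\qquad A_t=(\Omega\cap R_t)\cup(A\setminus R_t).$$
Both sets lie between $I_s$ and $J_s$, so their essential boundaries lie in $N$. At a point outside $\pe R_t$, the densities of $\Omega_t$ and $A_t$ behave like those of $\Omega$ and $A$ in some order. Hence
$$P(\Omega_t)+P(A_t)\leq P(\Omega)+P(A)+2\mH^n(\pe R_t\cap N).$$
Since $P(A_t)\geq P(A)$, we get $P(\Omega_t)\leq P(\Omega)+2\eta$.

The homotopy $\Omega\mapsto\Omega_t$ contracts $\Phi|_{\partial s}$ to the constant $A$. It therefore extends $\Phi$ over $s$, and (\ref{Eq:induct}) holds. We do this for one simplex in each pair $\{s,\sigma s\}$, and define $\Phi$ on the other by taking complements.

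Each $\pe\Phi(\xi)$ lies in the union of the essential boundaries of finitely many fixed sets and of at most $p$ sets from the finitely many paths $R_t$. So $\Phi$ has no concentration of mass on orbits, and $\omega^G_p(M)\leq L+2p\eta$. Letting $\eta\to0$ and $L\to w_p(M)$ finishes the proof.
\end{proof}

\end{document}
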